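\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\HC}{\widetilde{\operatorname{HC}}}
\newcommand{\on}{\,\llcorner\,}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Cutting families of cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a coarea inequality for families of mod $2$ cycles. Given a continuous $p$-parameter family $F(x)$ of $k$-cycles in $\R^N$, a compact set $K$ and $r>0$, there is a continuous family of chains $F'(x)$ that agree with $F(x)$ near $K$, lie in the $r$-neighbourhood of $K$, and satisfy
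$$\M(F'(x))\le \M(F(x))+C(N)\,p\,r^k,\qquad \M(\partial F'(x))\le C(N)\Big(\frac{\M(F(x))}{r}+p\,r^{k-1}\Big).$$
As an application we obtain, in all dimensions and codimensions, the parametric coarea inequality conjectured by Guth and Liokumovich, in its strong (``optimistic'') form. The place of the cut is chosen by means of Hausdorff content instead of mass.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Coarea inequalities.}

Chains in this paper are compactly supported flat chains with coefficients in $\Z_2$ (\cite{Fl}). We write $\M(Z)$ for the mass of $Z$, $\|Z\|$ for its mass measure, and $\cF(Z)$ for its flat norm. For $p\ge1$, a {\it $p$-parameter family} is a map from a compact metric space $X$ of covering dimension at most $p$ to a space of chains that is continuous in the flat topology and has bounded mass. The open $r$-neighbourhood of a set $K$ is denoted by $N_r(K)$.

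If $Z$ is a single $k$-cycle, the coarea inequality gives $t\in(r/2,r)$ such that the boundary of $Z\on N_t(K)$ has mass at most $2\M(Z)/r$. This cannot be done continuously in a family. A small, tightly wound spiral travelling away from $K$ will at some moment lie across the cut, however $t$ varies with the parameter (\cite[Section 1.3]{GL}). Our main theorem says that a family can nevertheless be cut, if one is allowed to repair the cycles near the cut. Up to an error $Cpr^k$, which does not depend on the cycles, the repair costs only a small fraction of the discarded mass.

\begin{theorem}\label{main}
Let $1\le k<N$ and $\epsilon\in(0,1]$. There is a constant $C=C(N,\epsilon)$ with the following property. Let $F$ be a $p$-parameter family of $k$-cycles supported in a compact set $Y\subset\R^N$. Let $K\subset\R^N$ be compact, $r>0$, and $A=\{y: r/2<dist(y,K)<r\}$. Then there is a continuous family of $k$-chains
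$$F'(x)=F(x)\on V(x)+E(x),\qquad x\in X,$$
where $V(x)$ is open, $N_{r/2}(K)\subset V(x)\subset N_r(K)$, the chains $E(x)$ and $\partial F'(x)$ are supported in $A\cap N_{\epsilon r}(Y)$, and
\begin{align}
\M(E(x))&\le \epsilon\,\|F(x)\|(A\setminus V(x))+Cp\,r^k,\label{eq:mass}\\
\M(\partial F'(x))&\le C\min\Big\{\frac{\|F(x)\|(A\setminus V(x))}{r},\ \nu\, r^{k-1}\Big\}+Cp\,r^{k-1}.\label{eq:bdry}
\end{align}
Here $\nu$ is the number of balls of radius $r$ needed to cover $Y\cap A$.
\end{theorem}

In particular, $\M(F'(x))\le\|F(x)\|(N_r(K))+Cpr^k$, with coefficient exactly $1$ in front of the mass. The estimates hold for each $x$ separately, and the mass of $F(x)$ is allowed to concentrate at points.

\subsection{The conjecture of Guth and Liokumovich.}

Guth and Liokumovich \cite{GL} proposed parametric versions of the isoperimetric and coarea inequalities, and showed that together they imply Gromov's Weyl law for the volume spectrum. The next theorem is their Optimistic Conjecture 1.5. (We take the number $r_0$, left unspecified there, to be $r$.)

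\begin{theorem}\label{cube}
Let $1\le k<n$ and $r\in(0,\frac12)$. For every $p$-parameter family $F$ of relative $k$-cycles in $([0,1]^n,\partial[0,1]^n)$ there is a continuous family $F'$ of $k$-chains in $[r,1-r]^n$ such that for all $x$
\begin{enumerate}
\item $F'(x)\on(r,1-r)^n=F(x)\on(r,1-r)^n$;
\item $\M(F'(x))\le\M(F(x))+c(n)\,p^{\frac{n-k-1}{n-1}}$;
\item the cycles $\partial F'(x)$ form a continuous family in $\partial[r,1-r]^n$;
\item $\M(\partial F'(x))\le c(n)\big(\frac{\M(F(x))}{r}+p^{\frac{n-k}{n-1}}\big)$.
\end{enumerate}
If $r\ge4p^{-\frac1{n-1}}$, then the term $\M(F(x))/r$ in {\rm(4)} can be omitted.
\end{theorem}

The last assertion goes beyond the conjecture. For manifolds we have the following version, where $M_r=\{y\in M: dist(y,\partial M)\ge r\}$.

\begin{theorem}\label{manifold}
Let $M$ be a compact Riemannian $n$-manifold with smooth non-empty boundary. There are $r_0,C>0$, depending only on $M$, such that for $r<r_0$ assertions {\rm(1)--(4)} of Theorem \ref{cube} hold with $M$, $M_r$, $C$ in place of $[0,1]^n$, $[r,1-r]^n$, $c(n)$, and with {\rm(2)} replaced by
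$$\M(F'(x))\le\big(1+Cp^{-\frac1{n-1}}\big)\M(F(x))+Cp^{\frac{n-k-1}{n-1}}.$$
\end{theorem}

Guth and Liokumovich also stated a more cautious conjecture, \cite[Conjecture 1.6]{GL}. It assumes that there is no concentration of mass, permits a perturbation of $F$ in the interior, and allows the additional error $\M(F(x))p^{-1/(n-1)}/r$ in (2). Theorem \ref{manifold} gives its mass and boundary estimates for all smooth domains. We do not treat the other domains with corners allowed there, or the technical requirement that $\partial F'$ be $\delta$-localized.

Earlier results concern $k=1$. The cautious conjecture was proved for $k=1$, $n=3$ in \cite{GL}. For $k=1$ and $n\ge4$ Staffa (\cite{S1}, see also \cite[Theorem 1.4]{S2}) obtained a perturbation with mass at most $(1+o(1))\M(F(x))+Cp^{\frac{n-2}{n-1}+\alpha}$ and boundary mass at most $Cp^{1+\alpha}$, for each $\alpha\in(0,1)$ and large $p$. Both results assume no concentration of mass. To our knowledge, the optimistic conjecture was open even for $k=1$. The Weyl law itself is now known for mod $2$ cycles of every dimension: see \cite{LMN} for $k=n-1$, \cite{GL,S2} for $k=1$, and the recent preprint \cite{X} for the remaining cases. None of these results is used below.

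\smallskip\noindent
{\bf Remarks and questions.}
1. The exponent of $p$ in (4) is optimal. As observed in \cite{GL}, if $F$ is a sweepout with $p$ parameters, then $\partial F'$ is a sweepout of the same order of the boundary of the smaller cube. By \cite{Gu}, its maximal mass is at least of order $p^{\frac{n-k}{n-1}}$, while the mass of $F$ can be of the smaller order $p^{\frac{n-k}{n}}$. We do not know whether the exponent in (2) is optimal.

\noindent
2. Does Theorem \ref{main} hold for integral cycles? Our proof needs the multiplicities to be bounded.

\noindent
3. Can the constant in (\ref{eq:mass}), together with the one in the first bound of (\ref{eq:bdry}), be chosen to depend only on $k$ and $\epsilon$?

\subsection{Hausdorff content with respect to a family of cubes.}\label{content}

Liokumovich, Lishak, Nabutovsky and Rotman \cite[Section 3]{LLNR} measure a set by the sum of the $k$th powers of the radii of those balls of a {\it fixed} covering that are needed to cover it. They use this version of Hausdorff content to choose balls to be cut out, so that the content removed pays for closing up the holes. Their argument adapts the method of Gromov \cite{Gr} and Wenger \cite{W}, who worked with volume. We follow the same scheme.

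For a finite family $\mathcal C$ of dyadic cubes and $U\subset\R^N$ put
$$\HC_k(U;\mathcal C)=\sum_{Q\in\mathcal C,\ c_Q\in U}\rho_Q^k,$$
where $c_Q$ is the centre of $Q$ and $\rho_Q$ is its side. Suppose that all the sides lie between $a$ and $b$. Three properties of this quantity matter to us.
\begin{enumerate}
\item {\it It has a gap.} It is either $0$ or at least $a^k$.
\item {\it It saturates.} The content of a cube of side $R\ge b$ is at most $C(N)(R/a)^Na^k$, whatever $\mathcal C$ is. (Here we use that $k<N$.)
\item {\it It can be paid for by mass.} Suppose that a measure gives mass at least $c\rho_Q^k$ to a fixed dilate of each $Q\in\mathcal C$. Then the content of $U$ is bounded by the measure of a neighbourhood of $U$, up to a factor of order $1+\log(b/a)$.
\end{enumerate}
Mass has neither of the first two properties. The spiral above can have arbitrarily large mass, but its content is bounded by the second property.

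\subsection{Plan of the paper.}

In section 2 we write $F(x)$ as a coarse cycle $P(x)$ plus a series of small cycles $C_Q(x)$, one for each dyadic cube $Q$. All terms are continuous in $x$. The cycle $C_Q(x)$ vanishes unless $F(x)$ has mass at least of order $\rho_Q^k$ near $Q$, and we pay about $\rho_Q^k$ for it, however large that mass is. Continuity requires switching between different discrete approximations of $F$. As in Guth's work on widths \cite{Gu}, general position in the parameter space allows at most $p$ simultaneous switches at each scale. We perform each switch along a space-filling order of the cube, so that their costs add up linearly. At the end of the section we cut the coarse cycle.

In section 3 we decide which of the small cycles to keep. The cost of a cut is the content of the cubes lying across it. We enlarge the discarded region in infinitely many steps, each time by a union of balls. The radius of a ball is increased until the content near its boundary is a small fraction of the content inside. The gap and the saturation guarantee that this happens. Good radii do not depend continuously on $x$, but at most $p$ balls of each step are between two good radii, and by saturation these balls are cheap. This proves Theorem \ref{main}.

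Section 4 deduces Theorems \ref{cube} and \ref{manifold}.

\section{A Federer--Fleming decomposition for families}

In sections 2 and 3, $C$ and $c$ denote positive constants that depend only on $N$, and $q=N-k$. We write $|y|$ for the maximum norm. Balls, neighbourhoods and Lipschitz constants of real functions refer to this norm, except for the sets in the statement of Theorem \ref{main}. Mass is always Euclidean.

Fix a cube $\Gamma$ with integer vertices that contains the $10$-neighbourhood of $Y$. Let $\cD_j$, $j\ge0$, be the set of closed dyadic cubes of side $2^{-j}$ in $\Gamma$; we call $j$ their {\it level}. By $3Q$ and $5Q$ we denote the open concentric dilates of $Q$.

We use two standard filling inequalities (\cite{FF,Fl}). By the {\it cone inequality}, a cycle $Z$ of positive dimension in a cube of side $\rho$ bounds a chain of mass at most $C\rho\M(Z)$ in this cube. The {\it relative inequality} concerns an open box $O$ with sides between $\rho$ and $3\rho$, and a chain $Z$ of finite mass and dimension less than $N$ with $\partial Z=0$ in $O$. It provides a chain $W$ with $\partial W=Z$ in $O$ and $\M(W)\le C\rho\|Z\|(O)$. One obtains $W$ by pushing $Z$ radially out of $O$ from an average point.

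\begin{lemma}[General position]\label{dim}
Suppose that $\dim X\le p$ and that finitely many finite open coverings $\{U^\alpha_i\}_i$ of $X$ are given. Then there are partitions of unity $\{t^\alpha_i\}_i$, with $t_i^\alpha=0$ outside $U_i^\alpha$, such that for every $x$
$$\sum_\alpha\big(\#\{i:t_i^\alpha(x)>0\}-1\big)\le p.$$
\end{lemma}

\begin{proof}
Arbitrary subordinate partitions of unity define a map from $X$ to a product of simplices. We need to move it to the $p$-skeleton so that the image of each point stays in the smallest closed face containing it. Treat the faces $\Phi$ of dimension greater than $p$ in order of decreasing dimension. The preimage of $\Phi$ is compact and has dimension at most $p$, and $\partial\Phi$ is a sphere of dimension at least $p$. So the map from the preimage of $\partial\Phi$ to $\partial\Phi$ extends to the preimage of $\Phi$ (\cite[Theorem VI.4]{HW}). Replace the map there by this extension.
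\end{proof}

\subsection{Chains dual to labellings.}

Let $\mathcal L$ be a set of labels. An {\it $i$-cochain} is a symmetric function $a:\mathcal L^{i+1}\to\Z_2$ that vanishes whenever two arguments coincide. Its coboundary $\delta a$, given by the usual formula, is again a cochain. A {\it labelling of level $m$} is a map $\ell:\cD_m\to\mathcal L$.

Let $f\not\subset\partial\Gamma$ be an $(N-i)$-dimensional face of the grid of level $m$. The centres of the $2^i$ cubes containing $f$ span an $i$-cube. Triangulate it in the standard way by $i!$ simplices, one for each increasing path of $i$ edges. The vertices of these simplices carry labels. Let $a(f)$ be the sum of the values of $a$ on these simplices, and put
$$D(a,\ell)=\sum_f a(f)\,f.$$
The triangulations agree on common faces, so
\begin{equation}\label{eq:dual}
\partial D(a,\ell)=D(\delta a,\ell)\quad\text{in the interior of }\Gamma.
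\end{equation}
The chain $D(a,\ell)$ does not change if $\ell$ is regarded as a labelling of level $m+1$. Indeed, a new face that lies in an old face of the same dimension sees the same labels. Any other new face has a normal direction along which the labels around it are constant, so each of its simplices has a repeated label. It is also clear that changing labels inside a cube changes $D(a,\ell)$ only in that closed cube.

Next we let labellings move. For each dyadic cube $Q$ of level $j$, match its subcubes $e$ of level $m$ with the dyadic intervals $I_e\subset[0,1)$ of length $2^{-N(m-j)}$. Do this for all $m$ so that inclusions are preserved. A {\it moving labelling of level $j$} consists of a partition of $\Gamma$ into cubes of levels $j$ and $j+1$, and of the following data for each cube $Q$ of the partition:
\begin{itemize}
\item finitely many continuous functions $\beta:X\to[0,1]$;
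\item a label for each $(x,u)\in X\times[0,1)$ that depends only on which of the inequalities $u<\beta(x)$ hold.
\end{itemize}
The distinct numbers $\beta(x)$ lying in $(0,1)$ are the {\it break points} of $Q$, and $b_Q(x)$ is their number. A subcube $e$ is {\it broken} if the interior of $I_e$ contains a break point. For $m>j$ let $\ell^m_x$ be the labelling of level $m$ that gives $e$ the label of the left endpoint of $I_e$.

\begin{lemma}\label{moving}
Let $a$ be an $i$-cochain, $i<N$. As $m\to\infty$, the chains $D(a,\ell_x^m)$ converge in mass, uniformly in $x$. The limit $D(a,\ell_x)$ is continuous in $x$ with respect to mass. Its mass in a cube $Q\in\cD_j$ is at most
$$C2^{-j(N-i)}\Big(1+\sum_{Q'}b_{Q'}(x)\Big),$$
where the sum is over the cubes of the partition that meet $Q$.
\end{lemma}

\begin{proof}
The mass of $D(a,\ell_x^{j+1})$ in $Q$ is at most $C2^{-j(N-i)}$. The labellings $\ell_x^m$ and $\ell_x^{m+1}$ differ only in broken subcubes of level $m$. There are at most $b_{Q'}(x)$ of them in $Q'$, and each changes the chain by mass at most $C2^{-m(N-i)}$. Summing over $m$ gives the convergence and the estimate.

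Fix $m$. If $x'$ is close enough to $x$, then $\ell^m_x$ and $\ell^m_{x'}$ differ on at most one subcube for each function $\beta$. So the corresponding chains differ in mass by at most $2^{-m(N-i)}$ times a number independent of $m$. Together with uniform convergence this gives continuity.
\end{proof}

\subsection{The decomposition.}

\begin{proposition}\label{decomp}
Let $F$ be as in Theorem \ref{main}. There are continuous families of $k$-cycles $P(x)$ and $C_Q(x)$, and closed sets $X_Q\subset X$, for $Q\in\bigcup_j\cD_j$, with the following properties. Say that $Q$ is \emph{marked at $x$} if $x\in X_Q$.
\begin{enumerate}[\rm(a)]
\item If $Q$ is marked at $x_0$, then $\|F(x)\|(5Q)\ge c\rho_Q^k$ for all $x$ near $x_0$.
\item $C_Q(x)$ is supported in $Q$, and it vanishes unless $Q$ is marked at $x$. If $\cS\subset\cD_j$, then
$$\sum_{Q\in\cS}\M(C_Q(x))\le C2^{-jk}\big(\#\{Q\in\cS:x\in X_Q\}+p\big).$$
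\item For every $J$ the cycle $F(x)+P(x)+\sum_{j<J}\sum_{Q\in\cD_j}C_Q(x)$ bounds a chain of mass at most $C2^{-J}(\M(F(x))+p)$.
\end{enumerate}
\end{proposition}

Note that (a) and (b) imply
\begin{equation}\label{eq:level}
\sum_{Q\in\cD_j}\M(C_Q(x))\le C(\M(F(x))+p).
\end{equation}

\begin{proof}
We encode $F$ by a cocycle, using Almgren's chain maps \cite{A} and local primitives as in Weil's proof of the de Rham theorem \cite{We}. Then we pass to dual chains.

\textit{The labels.} Let $\eta>0$ be small, depending on $\Gamma$, and put $\eta_j=\eta2^{-jN}$. The mass in an open set is lower semicontinuous. Hence for each $j$ there are finitely many points $x_v$ and closed sets $X_v$, $v\in V_j$, whose interiors cover $X$, such that
\begin{equation}\label{eq:cover}
\cF(F(x)+F(x_v))<\eta_j,\qquad \|F(x_v)\|(3Q)<\|F(x)\|(3Q)+\eta_j
\end{equation}
for all $Q\in\cD_j$ and all $x$ in a neighbourhood of $X_v$. We take the index sets $V_j$ disjoint. A {\it label of level $j$} is a pair $(Q,v)\in\cD_j\times V_j$. A set of labels is a {\it simplex} if their levels differ by at most one, their cubes have a common point, and their sets $X_v$ have a common point. It is a simplex {\it over $x$} if $x$ lies in all these $X_v$.

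\textit{The cocycle.} Consider the sets $\sigma\subset V_j\cup V_{j+1}$, for some $j$, such that $\bigcap_{v\in\sigma}X_v\ne\emptyset$. Put $\phi(v)=F(x_v)$. By induction on $i=\dim\sigma\ge1$ choose $(k+i)$-chains $\phi(\sigma)$ in $\Gamma$ with
$$\partial\phi(\sigma)=\phi(\partial\sigma),\qquad \M(\phi(\sigma))\le C(\Gamma)\eta_j.$$
This is possible by (\ref{eq:cover}) and the cone inequality. For $i>q$ we take $\phi(\sigma)=0$, as there are no non-zero $N$-cycles in $\R^N$. For a simplex $\tau$ of labels let $\phi(\tau)$ be the value of $\phi$ on its set of indices $v$ if these are distinct, and $0$ otherwise. Then $\partial\phi(\tau)=\phi(\partial\tau)$.

Let $O_\tau$ be the intersection of the cubes $3Q$ over all $(Q,v)\in\tau$. If $j$ is the smallest level in $\tau$, then $O_\tau$ is a box with sides between $2^{-j}$ and $3\cdot2^{-j}$. By induction on $i=\dim\tau<q$ we choose $(k+i+1)$-chains $W(\tau)$ such that
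$$\partial W(\tau)=\phi(\tau)+W(\partial\tau)\quad\text{in }O_\tau,$$
where $\partial\tau=0$ for a vertex. The right-hand side has no boundary in $O_\tau$, so the relative inequality applies. By induction it gives
\begin{equation}\label{eq:W}
\M(W(\tau))\le C2^{-j(i+1)}\Big(\max_{(Q,v)\in\tau}\|F(x_v)\|(3Q)+C(\Gamma)\eta2^{-jk}\Big).
\end{equation}
The last term is absent if all labels of $\tau$ have the same $v$.

If $\dim\tau=q$, then $\phi(\tau)+W(\partial\tau)$ is an $N$-chain without boundary in $O_\tau$. So it has a constant multiplicity $\omega(\tau)\in\Z_2$ there. Extend $\omega$ by zero to a $q$-cochain. Summing the definition over the facets of a $(q+1)$-simplex shows that $\delta\omega$ vanishes on simplices.

Suppose that $\omega(\tau)\ne0$. Then $\phi(\tau)+W(\partial\tau)$ has mass at least $2^{-jN}$. If $\eta$ is small, (\ref{eq:W}) and (\ref{eq:cover}) give a label $(Q,v)\in\tau$ such that
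\begin{equation}\label{eq:heavy}
\|F(x)\|(3Q)\ge c2^{-jk}\quad\text{for all $x$ in a neighbourhood of }X_v.
\end{equation}
Declare $Q\in\cD_j$ marked at $x$ if $\omega$ is non-zero on some simplex over $x$ whose cubes have level $j$ or $j+1$ and meet $Q$. This is a closed condition on $x$, and (\ref{eq:heavy}) gives (a). In particular, marked cubes do not meet $\partial\Gamma$.

\textit{The cycles.} Fix $j$. Apply Lemma \ref{dim} to copies of the covering by the interiors of the sets $X_v$, $v\in V_j$, one copy for each $Q\in\cD_j$. We get partitions of unity $t_v^Q$. Order $V_j$, divide $[0,1)$ into consecutive intervals of lengths $t^Q_v(x)$, and give them the labels $(Q,v)$. This is a moving labelling $\ell_j$ with
\begin{equation}\label{eq:breaks}
\sum_{Q\in\cD_j}b_Q(x)\le p.
\end{equation}
Put $P_j(x)=D(\omega,\ell_{j,x})$ and $P=P_0$.

Pass from $\ell_j$ to $\ell_{j+1}$ by making the replacement in one cube $Q\in\cD_j$ at a time, in a fixed order. In each intermediate labelling, the labels around any face form a simplex over $x$. So the chain dual to $\omega$ has no mass in unmarked cubes of $\cD_j$, and it is a cycle by (\ref{eq:dual}). Let $C_Q(x)$ be the change of this cycle at the step corresponding to $Q$. Then
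$$P_j+P_{j+1}=\sum_{Q\in\cD_j}C_Q,$$
and (b) follows from Lemma \ref{moving} and (\ref{eq:breaks}).

\textit{Proof of {\rm(c)}.} We have to fill $F(x)+P_J(x)$. Choose $v\in V_J$ with $x\in X_v$, and let $\ell$ be the labelling $Q\mapsto(Q,v)$ of level $J$. Passing from $\ell_{J,x}$ to $\ell$ one cube at a time, we write $P_J(x)+D(\omega,\ell)$ as a sum of cycles in marked cubes of level $J$. As in (\ref{eq:level}), their total mass is at most $C(\M(F(x))+p)$, and we fill them by cones. The cycle $F(x)+F(x_v)$ has a filling of mass at most $2^{-J}$ if $\eta$ is small. It remains to fill $F(x_v)+D(\omega,\ell)$.

Let $\tau$ range over the simplices formed by the labels $(Q,v)$, $Q\in\cD_J$. Let $1_\tau$ be the indicator cochain of $\tau$, and let $G_\tau$ be the translate of $D(1_\tau,\ell)$ by a vector $z$ with $|z|<2^{-J-1}$. It lies in $O_\tau$. By (\ref{eq:dual}), away from the translate of $\partial\Gamma$ its boundary is the sum of the chains $G_{\tau'}$ over the simplices $\tau'$ having $\tau$ as a facet. Note that $W(\tau)=0$ if a cube of $\tau$ meets $\partial\Gamma$.

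By slicing (see \cite{Wh}), for almost every $z$ the intersections $W(\tau)\cap G_\tau$ are defined and obey the product rule for the boundary. The average over $z$ of the mass of $W(\tau)\cap G_\tau$ is at most $C2^{J\dim\tau}\M(W(\tau))$. So by (\ref{eq:W}) and (\ref{eq:cover}) we can choose $z$ such that the chain $H=\sum_{\dim\tau<q}W(\tau)\cap G_\tau$ has mass at most $C2^{-J}(\M(F(x))+1)$. Its boundary is
$$\sum_{\dim\tau<q}\big(\phi(\tau)+W(\partial\tau)\big)\cap G_\tau+\sum_{\dim\tau\le q}W(\partial\tau)\cap G_\tau=F(x_v)+\sum_{\dim\tau=q}\omega(\tau)G_\tau,$$
because $\phi(\tau)=0$ for these simplices when $\dim\tau>0$. The last sum is the translate of $D(\omega,\ell)$ by $z$. By (a) this cycle has mass at most $C\M(F(x))$, so translating it back sweeps out mass at most $C2^{-J}\M(F(x))$.
\end{proof}

\subsection{Cutting the coarse cycle.}

\begin{lemma}\label{coarse}
Let $P$ be the family constructed above, and let $g_x:\R^N\to\R$ be $1$-Lipschitz functions depending continuously on $x$. Call $Q\in\cD_0$ \emph{central at $x$} if it is marked at $x$ and $|g_x(c_Q)|\le4$. Let $n(x)$ be the number of such cubes, and let $\Sigma$ be the union of all cubes that are central at some $x$. Then there is a continuous family of $k$-chains $B(x)$ such that the chains
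$$B(x)+P(x)\on\{g_x>0\}\qquad\text{and}\qquad\partial B(x)$$
are supported in the $2$-neighbourhood of $\Sigma$ and have mass at most $C(n(x)+p)$.
\end{lemma}

\begin{proof}
For each dyadic cube put
\begin{equation}\label{eq:w}
w_Q(x)=\min\{1,\max\{0,g_x(c_Q)/\rho_Q\}\}.
\end{equation}
Enrich the moving labelling $\ell_0$ by attaching to the label of $(x,u)$ in $Q$ a tag, equal to $1$ if $u<w_Q(x)$ and to $0$ otherwise. This adds at most one break point to each cube. Call the result $\tilde\ell$. Let $\tilde\omega$ be $\omega$ multiplied by the product of the tags of its arguments, and put $\tilde B(x)=D(\tilde\omega,\tilde\ell_x)$.

A cube $Q$ that is not central is of one of three kinds. It is unmarked; or all tags in the cubes meeting it are $1$, and $g_x>0$ on $Q$; or all these tags are $0$, and $g_x<0$ on $Q$. In each case $\tilde B(x)$ agrees with $P(x)\on\{g_x>0\}$ on $Q$, and $\delta\tilde\omega$ vanishes on the labels around any face in $Q$. There are at most $n(x)+p$ break points in central cubes, and at most $C(n(x)+p)$ in the cubes meeting them. If $k\ge2$, Lemma \ref{moving} applies to both $\tilde\omega$ and $\delta\tilde\omega$, and we can take $B=\tilde B$.

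\textit{The case $k=1$.} The estimate for $\tilde B$ still holds, but $\partial\tilde B(x)$ may have infinitely many points, accumulating in the broken subcubes. We correct it in two steps. The first uses homotheties, as in the interpolation arguments of \cite[Section 2]{GL}. Fix a large level $m$.

Let $\beta$ be one of the functions defining $\tilde\ell$ in a cube $Q\subset\Sigma$, and let $e\subset Q$ have level $m$. Give the pair $(\beta,e)$ the weight $\max\{0,1-dist(\beta(x),I_e)/length(I_e)\}$. Let $\theta_i(x,u)$ be the largest weight of a pair for which the $i$th coordinate projection of $e$ contains $u$, and $0$ if there is no such pair. Define $\pi_x:\R^N\to\R^N$ by
$$\pi_x(y)_i=y_i-\int_{-\infty}^{y_i}\theta_i(x,u)\,du.$$
This map does not increase Euclidean distances, depends continuously on $x$, and is constant on each broken subcube of level $m$ in $\Sigma$. Each $\beta$ gives positive weight to at most three subcubes. So for large $m$ the map $\pi_x$ moves points by less than $1/2$. Put $h_s=s\cdot id+(1-s)\pi_x$.

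For $s\in[0,1)$ modify $\tilde\ell_x$ in $\Sigma$ by giving the whole of each subcube $e$ of level $m$ one label, namely that of the point dividing $I_e$ in the ratio $s:(1-s)$. The resulting labelling is constant between consecutive points of a partition $0=s_0<\dots<s_{l+1}=1$. Let $B_0,\dots,B_l$ be the corresponding chains dual to $\tilde\omega$, and put
$$T(x)=\sum_{i=0}^l\big(h_{s_i\#}+h_{s_{i+1}\#}\big)\big(\tilde B(x)+B_i\big).$$
This is a continuous family. Indeed, each pattern of the inequalities defining the labels in $\Sigma$ occurs on an interval of values of $s$. The endpoints of this interval depend continuously on $x$, and its term tends to zero in the flat norm when it degenerates.

The chains $\tilde B(x)+B_i$ are supported in the broken subcubes of level $m$ in $\Sigma$. Their masses are $O(2^{-m})$, and $l$ is bounded independently of $m$ and $x$. So $\M(T(x))\le1$ for large $m$. Also $h_0=\pi_x$ maps their supports to finite sets, and hence maps these $1$-chains to zero. Telescoping gives
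$$Z_m:=\partial(\tilde B(x)+T(x))=\partial B_l+\sum_{i=1}^lh_{s_i\#}(\partial B_{i-1}+\partial B_i).$$
As $s$ grows, each break point changes the label of at most one subcube, and only those in central cubes affect the boundary. So the last sum has at most $C(n(x)+p)$ points. The cycle $\partial B_l$ lies in the lattice $2^{-m}\Z^N$.

In the second step we merge lattice points. Let $\Phi_i$ act on each coordinate by the continuous function that fixes $2^{1-i}\Z$, is constant on the first half of each complementary interval, and is affine on the second half. Put $Z_{i-1}=\Phi_{i\#}Z_i$ for $i=m,\dots,1$. The composition $\Phi_{i+1}\circ\dots\circ\Phi_m$ maps $2^{-m}\Z^N$ to $2^{-i}\Z^N$ and maps each cube of level $i$ to itself.

The central cubes contain at most $n(x)+p$ broken subcubes of level $i$. Outside these subcubes, the count in the proof of Lemma \ref{moving} shows that $\partial B_l$ has at most $C(i+1)(n(x)+p)$ points. Its points inside them are mapped to their vertices. Since the coefficients are in $\Z_2$, we get
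$$\M(Z_i)\le C(i+1)(n(x)+p).$$
Join each point $y$ of $Z_i$ to $\Phi_i(y)$ by a segment, for $1\le i\le m$. These segments are the traces of fixed Lipschitz homotopies, so their sum $T'(x)$ is continuous in $x$. It has boundary $Z_m+Z_0$, and its mass is at most $C\sum_i(i+1)2^{-i}(n(x)+p)$. Altogether the maps $\Phi_i$ move a point by less than $1$. Thus $B=\tilde B+T+T'$ has the required properties.
\end{proof}

\section{Parametric coarea inequality}

\subsection{The inequality for Hausdorff content.}

Let $L$ be a large integer. Put
$$\sigma_{-1}=2^L,\qquad \Lambda_s=2^{L+s},\qquad \sigma_s=\sigma_{s-1}/\Lambda_s\quad(s\ge0).$$
Thus $\sigma_0=1$. A dyadic cube has {\it generation $s$} if $\sigma_{s+1}<\rho_Q\le\sigma_s$. Each generation consists of $L+s+1$ levels. Let $\HC^s_x(U)$ be the $k$-dimensional content of $U$ with respect to the cubes of generation $s$ that are marked at $x$. The properties listed in section \ref{content} take the following form.
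\begin{enumerate}[(H1)]
\item If $\HC^s_x(U)\ne0$, then $\HC^s_x(U)\ge\sigma_{s+1}^k$.
\item If $U$ lies in a ball of radius $4\sigma_{s-1}$, then $\HC_x^s(U)\le C\Lambda_s^{2N}\sigma_{s+1}^k$.
\item Let $U^+$ be the $3\sigma_s$-neighbourhood of $U$. For each $x_0$ and all $x$ near $x_0$,
$$\HC^s_x(U)\le\HC^s_{x_0}(U)\le C(L+s)\,\|F(x)\|(U^+).$$
\end{enumerate}
In (H2) we used $\sigma_{s-1}/\sigma_{s+1}=2\Lambda_s^2$. The first inequality in (H3) holds because the sets $X_Q$ are closed. The second follows from Proposition \ref{decomp}(a), since the cubes $5Q$ of one level have bounded overlap.

\begin{proposition}\label{coarea}
Let $\gamma>0$ and $L\ge L(N,\gamma)$. Let $f:\R^N\to\R$ be a $1$-Lipschitz function that tends to $-\infty$ at infinity. Then there are $1$-Lipschitz functions $g_x$, depending continuously on $x$, such that $f-7\cdot2^L\le g_x\le f$ and
\begin{equation}\label{eq:coarea}
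\sum_{s\ge0}\HC^s_x\big(\{|g_x|\le4\sigma_s\}\big)\le\gamma\,\|F(x)\|\big(\{g_x<0,\ |f|<7\cdot2^L\}\big)+C(N,L)\,p.
\end{equation}
\end{proposition}

\begin{proof}
We construct $1$-Lipschitz functions $f=g^{-1}\ge g^0\ge g^1\ge\dots$, depending continuously on $x$, which we omit from the notation. Suppose that $g^{s-1}$ has been constructed, and write $\sigma=\sigma_{s-1}$. For $z\in\sigma\Z^N$ let $U(z,\lambda)$ be the open ball with centre $z$ and radius $\lambda$, and let
$$S(z,\lambda)=\{y:\big||y-z|-\lambda\big|\le11\sigma_s\}.$$
We take $L$ so large that $11\sigma_s<\sigma$.

\textit{Good radii.} Consider the radii $\lambda_i=2\sigma+30i\sigma_s$ for $0\le i\le I=\lfloor\Lambda_s/30\rfloor$. They lie in $[2\sigma,3\sigma]$. Put $\gamma'=\gamma/(2\cdot7^N)$. Say that $\lambda_i$ is {\it good for $z$ at $x_0$} if
\begin{equation}\label{eq:good}
\HC^s_x(S(z,\lambda_i))\le\gamma'\,\|F(x)\|(U(z,\lambda_i))
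\end{equation}
for all $x$ near $x_0$. This is an open condition on $x_0$.

We claim that a good radius always exists. Put $a_i=\HC^s_{x_0}(S(z,\lambda_i))$, and suppose that
$$a_i>\Lambda_s^{-1/2}(a_0+\dots+a_{i-1})\qquad\text{for all }0\le i\le I.$$
Then $a_0>0$, so by (H1) we have $a_0+\dots+a_I\ge(1+\Lambda_s^{-1/2})^I\sigma_{s+1}^k$. The shells $S(z,\lambda_i)$ are disjoint, so for large $L$ this contradicts (H2). Hence the opposite inequality holds for some $i$. The $3\sigma_s$-neighbourhoods of the preceding shells lie in $U(z,\lambda_i)$. So (H3) gives (\ref{eq:good}) with $C(L+s)2^{-(L+s)/2}$ in place of $\gamma'$. For large $L$ this number is at most $\gamma'$ for all $s$, which proves the claim.

\textit{The inductive step.} Put $\lambda_*=-|\sup f|$. At a point $x$ we allow the following options for $z$:
\begin{itemize}
\item the number $\lambda_*$, if $|g^{s-1}(z)|>2\sigma$;
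\item any good radius, if $|g^{s-1}(z)|<3\sigma$.
\end{itemize}
For each $z$, the sets where the various options are allowed form a finite open covering of $X$. For all but finitely many $z$ the option $\lambda_*$ is allowed everywhere, and we put $\lambda_z=\lambda_*$. Apply Lemma \ref{dim} to the remaining coverings, and let $\lambda_z(x)$ be the average of the options with the resulting weights. At a given $x$, at most $p$ points $z$ have more than one option with positive weight. Call these points {\it exceptional}. Call $z$ {\it regular} if all its weight is on one good radius. Put
$$g^s(y)=\min\Big\{g^{s-1}(y),\ \min_z\big(|y-z|-\lambda_z\big)\Big\}.$$
Only regular and exceptional points affect this minimum. They satisfy $|g^{s-1}(z)|<3\sigma$ and $\lambda_z\le3\sigma$. Therefore $g^s\ge g^{s-1}-6\sigma$. So the functions $g^s$ converge uniformly to a $1$-Lipschitz function $g=g_x$, and
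\begin{equation}\label{eq:tail}
g^s-7\sigma_s\le g\le g^s\qquad(s\ge-1).
\end{equation}

Each step moves the zero set by a definite amount:
\begin{equation}\label{eq:advance}
g^{s-1}(y)\le\sigma_{s-1}\quad\Longrightarrow\quad g^s(y)\le-\sigma_{s-1}.
\end{equation}
To see this, we may assume that $|g^{s-1}(y)|\le\sigma$. A lattice point $z$ with $|y-z|\le\sigma/2$ is then not allowed the option $\lambda_*$. So $\lambda_z\ge2\sigma$ and $g^s(y)\le-\sigma$.

\textit{Proof of inequality {\rm(\ref{eq:coarea})}.} Suppose that $|g(y)|\le4\sigma_s$. By (\ref{eq:tail}), $|g^s(y)|\le11\sigma_s<\sigma$. By (\ref{eq:advance}), $g^{s-1}(y)>\sigma$. Hence $g^s(y)=|y-z|-\lambda_z$ for a regular or exceptional $z$, and $y\in S(z,\lambda_z)$. We use (\ref{eq:good}) for regular points and (H2) for exceptional ones:
\begin{equation}\label{eq:step}
\HC^s_x\big(\{|g|\le4\sigma_s\}\big)\le\gamma'\sum_{z\ \rm regular}\|F(x)\|(U(z,\lambda_z))+Cp\,\Lambda_s^{2N}\sigma_{s+1}^k.
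\end{equation}
Since $\sigma_{s+1}\le2^{-s^2/2}$, the last terms add up to at most $C(N,L)p$.

On a ball $U(z,\lambda_z)$ that appears in (\ref{eq:step}) we have $g^s<0$ and $g^{s-1}>-6\sigma_{s-1}$. By (\ref{eq:tail}), it follows that $g<0$ and $|f|<7\cdot2^L$ there. A point lies in at most $7^N$ balls of one step. It also lies in balls of at most two steps. Indeed, if $y$ lies in a ball of step $t$, then $g^{t+1}(y)\le-\sigma_t$ by (\ref{eq:advance}). So $g^{s-1}(y)\le-\sigma_t<-6\sigma_{s-1}$ for all $s\ge t+2$. Summing (\ref{eq:step}) over $s$ now gives (\ref{eq:coarea}).
\end{proof}

\subsection{Proof of Theorem \ref{main}.}

We choose $\gamma$ small and then $L$ large, both depending only on $N$ and $\epsilon$. The statement is scale invariant, so we may assume that $r=100\sqrt N\,2^L$. Apply Proposition \ref{decomp} to $F$, and then apply Proposition \ref{coarea} to
$$f(y)=\frac1{\sqrt N}\Big(\frac{3r}4-dist(y,K)\Big),$$
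where $dist$ is Euclidean. Then $A=\{|f|<25\cdot2^L\}$, and the set $V(x)=\{g_x>0\}$ lies between $N_{r/2}(K)$ and $N_r(K)$. Let $B$ be given by Lemma \ref{coarse} for the functions $g_x$.

Let $C'_Q(x)$ be the image of $C_Q(x)$ under the homothety with centre $c_Q$ and ratio $w_Q(x)$, defined in (\ref{eq:w}). Put
$$F'(x)=B(x)+\sum_{j\ge0}\sum_{Q\in\cD_j}C'_Q(x).$$
By (\ref{eq:level}) and the cone inequality, the series converges in the flat norm, uniformly in $x$. So $F'$ is continuous and $\partial F'=\partial B$.

Fix $x$ and omit it from the notation. Let $\mathcal W$ be the set of marked cubes $Q$ with $|g(c_Q)|\le4\sigma_s$, where $s$ is the generation of $Q$. Inequality (\ref{eq:coarea}) gives
\begin{equation}\label{eq:window}
\sum_{Q\in\mathcal W}\rho_Q^k\le\gamma\|F\|(A\setminus V)+C(N,L)p.
\end{equation}
Let $Q\notin\mathcal W$ have generation $s$. Then either $C_Q=0$; or $w_Q=1$ and $g>\sigma_s$ on $Q$; or $w_Q=0$ and $g<0$ on $Q$. In every case
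\begin{equation}\label{eq:outside}
C'_Q=C_Q\on\{g>t\}\qquad\text{for all }t\in(0,\sigma_s).
\end{equation}

Let $Z^s$ be the sum of $F$, $P$ and all cycles $C_Q$ of generations at most $s$. By Proposition \ref{decomp}(c), $Z^s$ bounds a chain $H^s$ of mass at most $C\sigma_{s+1}(\M(F)+p)$. By the classical coarea inequality there is $t_s\in(0,\sigma_s)$ for which the slice of $H^s$ by $\{g=t_s\}$ has mass at most $C(\M(F)+p)\sigma_{s+1}/\sigma_s$. The chain $Z^s\on\{g>t_s\}$ is the sum of this slice and $\partial(H^s\on\{g>t_s\})$. As $\sigma_{s+1}/\sigma_s\to0$, it tends to zero in the flat norm.

Add this chain to the corresponding partial sum of the series for $F'$, and use (\ref{eq:outside}). We find that $F'$ is the flat limit of
$$F\on\{g>t_s\}+\big(B+P\on\{g>t_s\}\big)+\sum_{Q\in\mathcal W,\ \rho_Q>\sigma_{s+1}}\big(C'_Q+C_Q\on\{g>t_s\}\big).$$
By Proposition \ref{decomp}(b),
$$\sum_{Q\in\mathcal W}\M(C_Q)\le C\sum_{Q\in\mathcal W}\rho_Q^k+Cp<\infty.$$
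So dominated convergence yields $F'=F\on V+E$, where
$$E=\big(B+P\on V\big)+\sum_{Q\in\mathcal W}\big(C'_Q+C_Q\on V\big).$$

The central cubes of Lemma \ref{coarse} are the cubes of $\mathcal W$ of side $1$. Hence
$$\M(E)+\M(\partial F')\le C\sum_{Q\in\mathcal W}\rho_Q^k+Cp.$$
Choose $\gamma$ with $C\gamma\le\epsilon$. Then (\ref{eq:window}) gives (\ref{eq:mass}) and the first bound in (\ref{eq:bdry}).

If $Q$ belongs to $\mathcal W$ for some $x$, then $|f(c_Q)|\le7\cdot2^L+4$ and $5Q$ meets $Y$. So for large $L$ the $2$-neighbourhood of $Q$ lies in $A\cap N_{\epsilon r}(Y)$. This proves the assertion about supports. It also shows that $5Q$ meets $Y\cap A$ for each central cube $Q$. So there are at most $C(N,L)\nu$ central cubes, and Lemma \ref{coarse} gives the second bound in (\ref{eq:bdry}). \qed

\section{The proof of the inequalities for relative cycles}

We prove Theorems \ref{cube} and \ref{manifold} together. In the first case let $M=[0,1]^n\subset\R^n$ and $N=n+1$. In the second case embed $M$ isometrically in some $\R^{N-1}$. We regard $\R^{N-1}$ as a hyperplane in $\R^N$ and put $K=M_r$.

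\textit{Passing to absolute cycles.} Let $u(y)=(y,dist_M(y,\partial M))\in\R^N$. Represent $F(x)$ by a chain with no mass on $\partial M$, and put
$$\hat F(x)=F(x)+u_\#F(x).$$
The operator $id+u_\#$ annihilates chains in $\partial M$. So $\hat F$ is a $p$-parameter family of absolute cycles in $Y=M\cup u(M)$.

The Euclidean distance from $K$ to $u(M)$ is at least $2\kappa r$ for some $\kappa=\kappa(M)\in(0,1)$. For the cube we can take $\kappa=1/4$. Put
$$\rho=\min\{\kappa r,\ p^{-\frac1{n-1}}\},$$
and apply Theorem \ref{main} to $\hat F$ and $K$, with $\epsilon=1/4$ and with $\rho$ in place of $r$. Since $\hat F=F$ in $N_\rho(K)$, we get a continuous family $\hat F'=F\on V+E$.

\textit{Projecting to $K$.} Let $\pi$ be the nearest point projection to $K$, and put $F'=\pi_\#\hat F'$. For the cube, $\pi$ is $1$-Lipschitz. In the smooth case, if $r_0$ is small, the sets $M$ and $M_r$, $r<r_0$, have reach bounded below by a positive constant. So $\pi$ is defined and $(1+C\rho)$-Lipschitz on the closed $\rho$-neighbourhood of $K$ (\cite[Theorem 4.8]{Fe}).

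Suppose that a point $y$ of this neighbourhood projects to $K\setminus\partial K$, where $\partial K$ is the boundary of $K$ in $M$. Then $y-\pi(y)$ is normal to $M$, and so $dist(y,M)=dist(y,K)$. This is impossible for $y\in M\setminus K$. It is also impossible on the supports of $E$ and $\partial\hat F'$. Indeed, their points are more than $\rho/2$ away from $K$, more than $\rho$ away from $u(M)$, and less than $\rho/4$ away from $Y$. Therefore $F'(x)$ agrees with $F(x)$ on $K\setminus\partial K$, and $\partial F'(x)$ lies in $\partial K$. This proves (1) and (3).

\textit{The estimates.} By (\ref{eq:mass}),
$$\M(\hat F'(x))\le\M(F(x))+Cp\rho^k\le\M(F(x))+Cp^{\frac{n-k-1}{n-1}}.$$
Together with the Lipschitz bound for $\pi$, this gives the mass estimate in both theorems.

We have $p\rho^{k-1}\le p^{\frac{n-k}{n-1}}$. If $\rho=\kappa r$, the first bound in (\ref{eq:bdry}) gives (4). Suppose that $\rho=p^{-\frac1{n-1}}$. The set $Y\cap A$ lies within distance $\rho$ of $\partial K$, so $\nu\le C\rho^{1-n}=Cp$. The second bound in (\ref{eq:bdry}) then gives
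$$\M(\partial F'(x))\le Cp^{\frac{n-k}{n-1}}.$$
This proves (4) in the remaining case, and also the last assertion of Theorem \ref{cube}. \qed

\end{document}
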